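\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\vr}{\varrho}
\newcommand{\vu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vz}{\mathbf z}
\newcommand{\vm}{\mathbf m}
\newcommand{\vR}{\mathbf R}
\newcommand{\vZ}{\mathbf Z}
\newcommand{\vJ}{\mathbf J}
\newcommand{\vU}{\mathbf U}
\newcommand{\vo}{\boldsymbol\omega}
\newcommand{\vp}{\boldsymbol\psi}
\newcommand{\tS}{\mathbb S}
\newcommand{\tD}{\mathbb D}
\newcommand{\tT}{\mathbb T}
\newcommand{\tI}{\mathbb I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Dr}{\mathsf D_r}
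\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Localized relative entropies and global weak solutions for the compressible Navier--Stokes system with unbounded or degenerate viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the barotropic Navier--Stokes system on the two- or three-dimensional torus has global finite energy weak solutions, for large data, when the shear and bulk viscosities depend on the density, satisfy no algebraic relation, and are not bounded above or below. Arbitrary power laws are admissible, provided the pressure grows fast enough and, if the viscosities vanish at the vacuum, has a cold component. The solutions obey the weak-strong uniqueness principle. The proof uses neither the effective viscous flux nor the Bresch--Desjardins entropy. Compactness of the density comes from a relative entropy inequality taken on small balls with respect to rigid motions.
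\end{abstract}

\section{Introduction}

A \emph{relative entropy} measures the distance from a weak solution to a more regular reference state. For the compressible Navier--Stokes system with constant viscosities, Feireisl, Jin and Novotn\'y \cite{FJN} derived the relative entropy inequality from the energy inequality alone, and obtained weak-strong uniqueness for all finite energy weak solutions. A result of this kind presupposes that weak solutions exist. This is not known for most fluids whose viscosity varies with the density. Here we use the relative entropy to prove existence.

The density $\vr$ and the velocity $\vu$ are defined on $(0,T)\times\Omega$, where $\Omega=(\mathbb R/\mathbb Z)^d$ and $d=2,3$. They satisfy
\begin{gather}
\partial_t\vr+\Div(\vr\vu)=0,\label{i1}\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\tS(\vr,\tD\vu),\label{i2}\\
\tS(\vr,D)=2\mu(\vr)\Big(D-\frac1d(\tr D)\tI\Big)+\eta(\vr)(\tr D)\tI,\label{i3}
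\end{gather}
where $\tD\vu$ is the symmetric part of $\nabla\vu$.

There are two main theories for large data. The first is due to Lions \cite{Li} and to Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}; see \cite{HPZ,LZ} for recent progress on the adiabatic exponent. It concerns constant viscosities and rests on the effective viscous flux. That quantity remains useful if only the bulk viscosity varies \cite{VK}, or if the viscosities depend on spatial averages of the density \cite{FMN}. Its compactness is lost when $\mu=\mu(\vr)$. Bresch and Jabin \cite{BJ} overcame a related difficulty for weakly anisotropic stresses.

The second theory, started by Bresch and Desjardins \cite{BD1,BD2}, requires
\begin{equation}\label{BD}
\eta(\vr)=2\big(\vr\mu'(\vr)-\mu(\vr)\big)+\frac2d\mu(\vr),
\end{equation}
which yields an estimate of $\nabla\vr$. At first it also needed drag terms or a \emph{cold pressure}, that is, a pressure tending to $-\infty$ at the vacuum. These were removed by Vasseur and Yu \cite{VY}, Li and Xin \cite{LX}, and Bresch, Vasseur and Yu \cite{BVY}. Relation \eqref{BD} is very rigid. For $\mu=\mu_0\vr^\alpha$ it leaves a single choice of $\eta$, and it fails for the viscous shallow water system derived in \cite{Ma}.

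Our goal is an existence theory for unbounded and degenerate viscosities with no relation between $\mu$ and $\eta$. It covers
\[
\mu=\mu_0+\mu_1\vr^\alpha,\ \ \eta=\eta_0+\eta_1\vr^{\alpha'}\ \text{ with }p=\vr^\gamma,
\]
and
\[
\mu=\mu_0\vr^\alpha,\ \ \eta=\eta_0\vr^{\alpha'}\ \text{ with }p=\vr^\gamma-\vr^{-k}.
\]
The exponents $\alpha,\alpha'>0$ and the positive coefficients are arbitrary, while $\gamma$ and $k$ must be large enough. To our knowledge, the literature contains no large data existence theorem for these laws without \eqref{BD}, symmetry or capillarity.

Let $H$ be the pressure potential, and let bars denote weak limits along a sequence of approximate solutions $\vr_n$, $\vu_n$. The defect $\cH=\Ov{H}-H(\vr)$ is the limit of the relative entropies of $\vr_n$ with respect to $\vr$. If the limit momentum equation could be multiplied by $\vu$, comparison with the limit energy balance would give
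\begin{equation}\label{i4}
\partial_t\cH+\Div(\cH\vu)+\big(\Ov p-p(\vr)\big)\Div\vu\le\Ov{\tS}:\tD\vu-\Ov{\tS:\tD\vu}.
\end{equation}
This is the idea of Bresch and Burtea \cite{BB} for the quasi-stationary Stokes system, where the multiplication is legitimate; see also \cite{FLM}. In our setting $\Ov p\Div\vu$ and $\Ov\tS:\tD\vu$ need not be integrable, and no energy equality is available.

We prove a renormalized form of \eqref{i4} instead. On each ball of radius $r$ we compare the fluid with the rigid motion that fits it best. The resulting relative energy satisfies a differential inequality whose error terms are controlled as long as the relative energy itself is bounded. We can therefore renormalize first and let $r\to0$ afterwards. Averaging the energy balance is in the spirit of \cite{DR,ED}, and renormalization goes back to DiPerna and Lions \cite{DL}. The right-hand side of \eqref{i4} has no sign, but it is at most $c(\vr)|\tD\vu|^2\cH$, which suffices to show that $\cH=0$.

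Section \ref{w} contains the hypotheses and the main theorem, which is proved in Section \ref{p}. Examples and weak-strong uniqueness are treated in Section \ref{a}.

\section{Main results}\label{w}

We assume that
\begin{equation}\label{w1}
p\in C^2(0,\infty),\quad p'>0,\quad \lim_{\vr\to\infty}\frac{p'(\vr)}{\vr^{\gamma-1}}\in(0,\infty)\quad\text{for some }\gamma\ge2.
\end{equation}
Define $H$ by $H''=p'/\vr$, $H(1)=1$, $H'(1)=0$. Then $H\ge1$. Adding a constant to $p$, we arrange that $\vr H'-H=p$. The viscosities are positive and locally Lipschitz on $(0,\infty)$, and
\begin{equation}\label{w2}
\mu+\eta\le cH^a,\qquad \frac1\mu+\frac1\eta\le cH^b,
\end{equation}
where $a,b\ge0$ satisfy
\begin{equation}\label{w3}
a+b<\frac2d,\qquad \frac1\gamma+3b<\frac4d-1.
\end{equation}
Near the vacuum we require one of the following.
\begin{itemize}
\item[(V)] The functions $p,\mu,\eta$ extend continuously to $\vr=0$, and $b=0$.
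\item[(C)] $\lim_{\vr\to0}\vr^{k+1}p'(\vr)\in(0,\infty)$ for some $k>0$.
\end{itemize}
Thus $H$ is comparable to $1+\vr^\gamma$ in case (V), and to $\vr^{-k}+\vr^\gamma$ in case (C). In both cases $|p|\le cH$.

\subsection{Finite energy weak solutions}

The initial data satisfy
\begin{equation}\label{w4}
\vr_0\ge0,\quad \int_\Omega\vr_0>0,\quad E_0:=\frac{|\vm_0|^2}{2\vr_0}+H(\vr_0)\in L^1(\Omega),
\end{equation}
with $\vm_0=0$ and $|\vm_0|^2/\vr_0=0$ where $\vr_0=0$.

\begin{Definition}\label{def}
A pair $\vr,\vu$ is a \emph{finite energy weak solution} with data $\vr_0,\vm_0$ if
\begin{itemize}
\item $0\le\vr\in C([0,T];L^1)$, $\vu\in L^2(0,T;W^{1,2/(1+b)})$, and $\vr\vu\in C_{\rm weak}([0,T];L^{2\gamma/(\gamma+1)})$;
\item \eqref{i1} and \eqref{i2} hold in the sense of distributions, with $\vr(0)=\vr_0$ and $\vr\vu(0)=\vm_0$;
\item $\partial_tB(\vr)+\Div(B(\vr)\vu)=(B(\vr)-\vr B'(\vr))\Div\vu$ for every $B\in C_c^1[0,\infty)$;
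\item for a.a.\ $\tau\in(0,T)$,
\begin{equation}\label{w5}
\int_\Omega\Big(\frac12\vr|\vu|^2+H(\vr)\Big)(\tau)+\int_0^\tau\!\!\int_\Omega\tS(\vr,\tD\vu):\tD\vu\le\int_\Omega E_0.
\end{equation}
\end{itemize}
\end{Definition}

By \eqref{w2} and \eqref{w5}, $\tS(\vr,\tD\vu)$ is an integrable function. No defect measure appears in the equations.

\subsection{Global existence}

\begin{Theorem}\label{T1}
Let $d=2$ or $3$. Assume \eqref{w1}--\eqref{w3} and either {\rm(V)} or {\rm(C)}. Then, for every $T>0$ and all data satisfying \eqref{w4}, system \eqref{i1}--\eqref{i3} has a finite energy weak solution on $(0,T)\times\Omega$.
\end{Theorem}

\begin{Remark}
The hypotheses restrict only the behavior as $\vr\to0$ and $\vr\to\infty$. On any compact range of positive densities, the two viscosities are arbitrary positive Lipschitz functions.
\end{Remark}

\begin{Remark}
The energy bounds the viscosities in $L^{1/a}$ and their inverses in $L^{1/b}$. The first condition in \eqref{w3} is thus Trudinger's condition \cite{Tr} for non-uniformly elliptic equations. The second makes the energy flux integrable, and forces $\gamma>3$ if $d=3$. We do not treat $\gamma\le3$ in three dimensions, nor viscosities that vanish at the vacuum in the absence of a cold pressure.
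\end{Remark}

\section{Proof of the main result}\label{p}

We abbreviate $L^{t_1}(0,T;X(\Omega))$ to $L^{t_1}X$. The symbol $\lesssim$ means $\le$ up to a constant that is independent of the approximation parameters and of the radius $r$.

\subsection{Preliminaries}

Since $H\ge1$ and the inequalities \eqref{w3} are strict, we may increase $b$ and assume $b>0$. In case (V) we keep in mind that the viscosities are bounded below. Put
\[
\frac1q=\frac{1+b}2,\qquad \frac1m=\frac1q-\frac1d,
\]
so that $1<q<2$ and $W^{1,q}\subset L^m$. By \eqref{w3} there is $\theta$ with
\begin{equation}\label{p1}
\frac2m<\theta,\qquad a+\theta<1,\qquad \frac1\gamma+2\theta+b<1.
\end{equation}
We call such $\theta$ \emph{admissible}, and set $s=1+\theta$, $\ell=2/\theta$. Note that $b<\theta$, $2<\ell<m$ and $db<4/3$.

Suppose that $h\ge1$, $\cD\ge0$ and $\tT=\tS-P\tI$ satisfy
\begin{equation}\label{p2}
\vr^\gamma+|P|\lesssim h,\qquad|\tS|^2\lesssim\cD h^a,\qquad|\tD\vu|^2\lesssim\cD h^b.
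\end{equation}
This is so for $h=H(\vr)$, $P=p(\vr)$, $\tS=\tS(\vr,\tD\vu)$ and $\cD=\tS:\tD\vu$. H\"older's inequality then gives, for the normalized norms on a ball or on $\Omega$,
\begin{equation}\label{p3}
\|\tD\vu\|_q\lesssim\|h\|_1^{b/2}\|\cD\|_1^{1/2},\qquad
\|h\|_{\ell'}+\|\tT\|_{\ell'}\lesssim\|h\|_1^{(1-\theta)/2}\|\cD+h^s\|_1^{1/2}.
\end{equation}

Let $H(\sigma|\vr)=H(\sigma)-H(\vr)-H'(\vr)(\sigma-\vr)$, with $\vr$ in a compact subset of $(0,\infty)$. Then $H(\sigma|\vr)\gtrsim(\sigma-\vr)^2$ for $\vr/2\le\sigma\le2\vr$, and $H(\sigma|\vr)\gtrsim H(\sigma)$ otherwise. Hence
\begin{equation}\label{p4}
|p(\sigma)-p(\vr)-p'(\vr)(\sigma-\vr)|\lesssim H(\sigma|\vr).
\end{equation}
As $a,b<1$, the quantities $(\mu(\sigma)-\mu(\vr))^2/\mu(\sigma)$ and $(\eta(\sigma)-\eta(\vr))^2/\eta(\sigma)$ obey the same bound. Young's inequality then yields, for symmetric $D,D'$,
\begin{equation}\label{p5}
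\big(\tS(\sigma,D)-\tS(\vr,D')\big):(D-D')\ge\tfrac12\tS(\sigma,D-D'):(D-D')-c|D'|^2H(\sigma|\vr).
\end{equation}

\subsection{A compactness result}

In our approximations the mass is transported by a corrected velocity $\vv_n=\vu_n+\vz_n$. Write
\[
E_n=\tfrac12\vr_n|\vu_n|^2+H(\vr_n),\quad \tT_n=\tS(\vr_n,\tD\vu_n)-p(\vr_n)\tI,\quad \cD_n=\tS(\vr_n,\tD\vu_n):\tD\vu_n,
\]
and consider
\begin{gather}
\partial_t\vr_n+\Div(\vr_n\vv_n)=0,\label{c1}\\
\partial_t(\vr_n\vu_n)+\Div(\vr_n\vu_n\otimes\vv_n)=\Div\tT_n+\mathbf f_n,\label{c2}\\
\partial_tE_n+\Div(E_n\vv_n-\tT_n\vu_n)+\cD_n+p(\vr_n)\Div\vz_n\le k_n.\label{c3}
\end{gather}
These relations include their initial terms. They are tested with functions in $C_c^\infty([0,T)\times\Omega)$, non-negative in the case of \eqref{c3}.

\begin{Proposition}\label{P1}
Let $\theta$ be admissible. Let $\vr_n\ge0$, $\vu_n\in L^2W^{1,q}$ and $\vz_n$ satisfy \eqref{c1}--\eqref{c3}. Assume that
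\begin{itemize}
\item the initial values of $\vr_n$, $\vr_n\vu_n$, $E_n$ converge in $L^1$ to $\vr_0,\vm_0,E_0$ as in \eqref{w4};
\item $\mathbf f_n\to0$ in $L^1H^{-4}$, and $\langle k_n,\varphi\rangle\to0$ for each test function $\varphi$;
\item $E_n$ is bounded in $L^\infty L^1$, and $\cD_n+H(\vr_n)^s$ is bounded in $L^1L^1$;
\item $\vz_n$ is bounded in $L^\infty W^{1,2}$ and converges to $\vz$ in $L^\infty L^m$;
\item $p(\vr_n)\rightharpoonup\Ov p$ in $L^sL^s$, the product $\Ov p\Div\vz$ is integrable, and for all test functions $\varphi\ge0$
\begin{equation}\label{c4}
\liminf_n\iint\varphi\,p(\vr_n)\Div\vz_n\ge\iint\varphi\,\Ov p\Div\vz.
\end{equation}
\end{itemize}
Then, along a subsequence, $\vr_n\to\vr$ almost everywhere and $\vu_n\rightharpoonup\vu$ in $L^2W^{1,q}$. The limit solves \eqref{c1}, \eqref{c2} with $\mathbf f=0$. If $\vz=0$, it is a finite energy weak solution.
\end{Proposition}

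The proof occupies Sections \ref{s1}--\ref{s4}. We pass to subsequences without comment.

\subsubsection{Weak limits}\label{s1}

\emph{Step 1: velocity.} By \eqref{p3}, Korn's inequality and the lower bound on the total mass, $\vu_n$ and $\vv_n$ are bounded in $L^2W^{1,q}$. Also by \eqref{p3}, $H(\vr_n)$ and $\tT_n$ are bounded in $L^2L^{\ell'}$. Write
\[
\vr|\vu|^2|\vv|=(\vr|\vu|^2)^\lambda\vr^{1-\lambda}|\vu|^{2-2\lambda}|\vv|
\]
with $\lambda$ slightly larger than $1/2$, and use $1/\gamma+4/m<1$. It follows that
\begin{equation}\label{c5}
\vr_n(1+|\vu_n|)^2(1+|\vv_n|)\ \text{ is bounded in }L^t((0,T)\times\Omega)\text{ for some }t>1.
\end{equation}

By the equations, $\vr_n$ converges in $C_{\rm weak}([0,T];L^\gamma)$ and $\vr_n\vu_n$ converges in $C_{\rm weak}([0,T];L^{2\gamma/(\gamma+1)})$. Both Lebesgue spaces embed compactly in the dual of $W^{1,q}$. So the limits are $\vr$ and $\vr\vu$, where $\vu$ is the weak limit of $\vu_n$.

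Put $\vu_n'=\vu_n-\vu$. Then $\iint\vr_n\vu_n\cdot\vu_n'\to0$. The products $\vu\cdot\vu_n'$ and $|\vu_n'|^2$ are bounded in $L^1W^{1,q_0}$, where $1/q_0=1/q+1/m<1$, and $W^{1,q_0}$ embeds compactly in $L^{\gamma'}$. We may therefore exchange $\vr_n$ and $\vr$ in front of these products, and obtain
\begin{equation}\label{c6}
\iint\vr|\vu_n'|^2\to0.
\end{equation}

\emph{Step 2: Young measure.} From now on a bar denotes the mean with respect to the Young measure of $(\vr_n,\tD\vu_n)$, whose variables are $(\sigma,D)$. Set
\[
h=\Ov{H(\sigma)},\quad \Ov\tS=\Ov{\tS(\sigma,D)},\quad \tT=\Ov\tS-\Ov p\,\tI,\quad\cD=\Ov{\tS(\sigma,D):D},\quad \vv=\vu+\vz.
\]
The functions $h$ and $\tT$ are the weak limits of $H(\vr_n)$ and $\tT_n$, and $\tT$ is symmetric. Moreover $\liminf\iint\varphi\cD_n\ge\iint\varphi\cD$ for $\varphi\ge0$. The Cauchy--Schwarz and Jensen inequalities show that the limit quantities satisfy \eqref{p2}. Finally,
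\[
h\in L^\infty L^1,\qquad \cG:=\cD+h^s+|\nabla\vz|^2\in L^1L^1.
\]

\emph{Step 3: vacuum.} The limit satisfies $\partial_t\vr+\Div(\vr\vv)=0$. By \eqref{p2} and Korn's inequality, $\vv\in L^{q_1}W^{1,q_1}$ with $1/q_1=1/2+b/(2s)$, while $\vr\in L^{\gamma s}L^{\gamma s}$. Since $2/\gamma+b\le s$, we have $1/q_1+1/(\gamma s)\le1$. In particular,
\begin{equation}\label{c7}
\vr\Div\vv\in L^1L^1.
\end{equation}
Under this condition on the exponents, the DiPerna--Lions lemma \cite{DL}, \cite[Chapter 6]{NS} states that $\vr\in C([0,T];L^1)$, and that the renormalized equation in Definition \ref{def} holds with velocity $\vv$.

Let $\chi$ be the indicator function of $\{\vr=0\}$. Take $B(\vr)=B_0(\vr/\lambda)$, where $B_0\ge0$ and $B_0=1$ on $[0,1]$. As $\lambda\to0$, both $B(\vr)$ and $B(\vr)-\vr B'(\vr)$ converge boundedly to $\chi$. Hence
\begin{equation}\label{c8}
\partial_t\chi+\Div(\chi\vv)=\chi\Div\vv.
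\end{equation}
Integrating the equation for $B(\vr)$ over $\Omega$, we see that $\int_\Omega B(\vr)\to\int_\Omega\chi$ uniformly in time. Thus $\chi\in C([0,T];L^1)$, and $|\{0<\vr(t)<\lambda\}|\to0$ uniformly in $t$. Together with \eqref{c6} and $\ell<m$, this gives
\begin{equation}\label{c9}
(1-\chi)\vu_n'\to0\quad\text{in }L^2L^\ell.
\end{equation}
The family $\{\chi(t)\}$ is compact in $L^{\gamma'}$, so we also have
\begin{equation}\label{c10}
\sup_t\int_\Omega\chi\vr_n\to0.
\end{equation}
In case (C), $\chi=0$ because $H(\vr)\le h$.

\emph{Step 4: the limit system.} By \eqref{c5}, \eqref{c9} and \eqref{c10} we may pass to the limit in all the kinetic terms. In the remaining part of the energy flux, namely $H(\vr_n)\vz_n+(H(\vr_n)\tI-\tT_n)\vu_n$, the only term that need not converge to its natural limit is
\[
\vJ_n=\chi\,\big(H(\vr_n)\tI-\tT_n\big)\vu_n'.
\]
It is bounded in $L^1L^1$, and converges weakly-$*$ to a measure $\vJ$. With $E=\frac12\vr|\vu|^2+h$ we obtain
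\begin{gather}
\partial_t\vr+\Div(\vr\vv)=0,\qquad \partial_t(\vr\vu)+\Div(\vr\vu\otimes\vv)=\Div\tT,\label{l1}\\
\partial_tE+\Div(E\vv-\tT\vu+\vJ)+\cD+\Ov p\Div\vz\le0,\label{l2}
\end{gather}
with initial values $\vr_0,\vm_0,E_0$.

\subsubsection{The localized relative energy}\label{s2}

We regard functions on $\Omega$ as periodic functions on $\mathbb R^d$. Let $K(y)=c\exp(-\sqrt{1+|y|^2})$ have integral one, and put $K_r=r^{-d}K(\cdot/r)$ for $0<r\le1$. At a point $(t,x)$ define
\[
[f]=\int f(t,y)K_r(y-x)\,dy,\qquad \{\mathbf g\}=\int\mathbf g(t,y)\cdot\nabla K_r(y-x)\,dy.
\]
Thus $[\Div\mathbf g]=-\{\mathbf g\}$. For $j=1,2,\dots$, let $\|\cdot\|_{t_1,j}$ be the normalized $L^{t_1}$ norm on the ball $B_j=B(x,jr)$. Then
\begin{equation}\label{k1}
\|f\|_{1,j}\lesssim e^j\,[|f|],\qquad
\Big[|\mathbf g|\Big(1+\frac{|y-x|}r\Big)\Big]+r\int|\mathbf g||\nabla K_r|\lesssim\sum_jj^{d+1}e^{-j}\|\mathbf g\|_{1,j}.
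\end{equation}

We first show that $\vJ$ is negligible where there is little vacuum. Let $\zeta_r$ be the weak-$*$ limit, as a measure on $[0,T]\times\Omega$, of $\int|\vJ_n(t,y)||\nabla K_r(y-x)|\,dy$. Then $|\{\vJ\}|\le\zeta_r$.

\begin{Lemma}\label{L1}
For small $\lambda>0$, the set where $[\chi]<\lambda$ has $\zeta_r$-measure $\lesssim\lambda^{1/2-1/m}$, uniformly in $r$.
\end{Lemma}

\begin{proof}
In case (C), $\zeta_r=0$. In case (V), $\nabla\vu_n$ is bounded in $L^2L^2$. By \eqref{c10}, the set $\{\chi=1,\ \vr_n>1\}$ has spatial measure tending to zero uniformly in time. As $\ell<m$, its contribution to $\vJ_n$ tends to zero in $L^1L^1$. Off this set, $|\vJ_n|\lesssim\chi(1+|\nabla\vu_n|)|\vu_n'|$.

If $[\chi]<\lambda$, then $\|\chi\|_{1,j}\lesssim\lambda e^j$, and $\chi=0$ on at least half of $B_1$. The H\"older and Sobolev--Poincar\'e inequalities give
\[
\|\chi\vu_n'\|_{2,j}\lesssim(\lambda e^j)^{1/2-1/m}j^c\big(r\|\nabla\vu_n'\|_{2,j}+\|(1-\chi)\vu_n'\|_{2,j}\big).
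\]
By \eqref{k1}, the integral of $\chi(1+|\nabla\vu_n|)|\vu_n'|$ against $|\nabla K_r|$ is then at most a constant times
\[
\lambda^{1/2-1/m}\sum_jj^ce^{-j/2}\big(1+\|\nabla\vu_n\|_{2,j}^2+\|\nabla\vu_n'\|_{2,j}^2+r^{-2}\|(1-\chi)\vu_n'\|_{2,j}^2\big).
\]
Integrate in $(t,x)$ and let $n\to\infty$. The last term disappears by \eqref{c9}. The set where $[\chi]<\lambda$ is relatively open, so the bound passes to $\zeta_r$.
\end{proof}

A \emph{rigid field} is a map $\vR(y)=\mathbf c+Wy$ with $W$ skew-symmetric. Put $E_\vR=\frac12\vr|\vu-\vR|^2+h$. Following the derivation of the relative entropy inequality in \cite{FJN}, we multiply the momentum equation by $-\vR$ and the continuity equation by $|\vR|^2/2$, and add the results to \eqref{l2}. Since $\tT:W=0$, we get
\begin{equation}\label{k2}
\partial_tE_\vR+\Div\big(E_\vR\vv-\tT(\vu-\vR)+\vJ\big)+\cD+\Ov p\Div\vz+\vr(\vu-\vR)\cdot W\vv\le0.
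\end{equation}
The \emph{localized relative energy} is
\[
\cE_r(t,x)=\min_\vR\Big([E_\vR]+\tfrac12r^{8/3}|W|^2\Big).
\]
We need rotations because the dissipation controls only $\tD\vu$, and Korn's inequality fails with rough weights. The penalty on $W$ will control the centrifugal force.

The function being minimized is $[E]$ plus a quadratic polynomial in $\vR$. By \eqref{l1}, the coefficients of this polynomial are absolutely continuous in $t$ and smooth in $x$. Its quadratic part is positive definite, since $[\vr]\ge c(r)>0$. Hence the minimizer is unique, and the derivatives of $\cE_r$ may be computed with the minimizer frozen. For fixed $r$, the function $\cE_r$ is bounded and uniformly Lipschitz in $x$.

From now on $\vR$ is the minimizer at $(t,x)$. Define the following functions of $y$:
\[
\vw=\vu-\vR,\qquad \vo=\vw+\vz-[\vw+\vz].
\]
Minimality gives $[\vr\vw]=0$. We also have $\vv-[\vv]=\vo+W(y-x)$, and $W(y-x)\cdot\nabla K_r(y-x)=0$ because $K$ is radial. Let $\Dr=\partial_t+[\vv]\cdot\nabla_x$. Averaging \eqref{l1}, \eqref{c8} and \eqref{k2}, we find
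\begin{gather}
\Dr[\vr]=\{\vr\vo\},\qquad \Dr[\chi]=\{\chi\vo\}+[\chi\Div\vv],\label{k3}\\
\Dr\cE_r\le I_1+I_2+I_3-[\cD+\Ov p\Div\vz]+\zeta_r,\label{k4}
\end{gather}
where
\[
I_1=\{h\vo-\tT\vw\},\quad I_2=\tfrac12\{\vr|\vw|^2\vo\},\quad I_3=-\big[\vr\vw\cdot W\big(W(y-x)+\vz-[\vz]\big)\big].
\]
In $I_3$ we used $\vw\cdot W\vw=0$ and $[\vr\vw]=0$.

\subsubsection{Removing the localization}\label{s3}

Let $W_1$ be the mean of the skew part of $\nabla\vu$ over $B_1$. Fix $\ep>0$ with $\frac12+\frac1{2\gamma}+b+2\ep<1$, and set
\[
\Gamma_r^2=\sum_je^{-\ep j}\|\cG\|_{1,j}+r^{4/3}|W_1|^2.
\]
Young's convolution inequality gives $\|W_1\|_{L^2L^2}\lesssim r^{-db/2}\|\nabla\vu\|_{L^2L^q}$, and $db/2<2/3$. Hence \emph{$\Gamma_r^2$ converges in $L^1L^1$ as $r\to0$}. Furthermore $\Gamma_r\gtrsim1$, and $\sup_r(\Gamma_r+|W_1|)<\infty$ almost everywhere by the maximal theorem.

\begin{Lemma}\label{L2}
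Fix $M>1$, and let $\mathcal U_r$ be the set where $[\vr]\ge1/M$ and $\cE_r\le M$. On $\mathcal U_r$,
\begin{equation}\label{k5}
|I_1|+|I_2|+|I_3|+|\{\vr\vo\}|+|\{\chi\vo\}|\lesssim\Gamma_r^2,
\end{equation}
with a constant depending on $M$. For a.a.\ $(t,x)$, as $r\to0$ through values for which $(t,x)\in\mathcal U_r$,
\begin{equation}\label{k6}
\begin{gathered}
I_1\to-h\Div\vv+\tT:\tD\vu,\qquad I_2,I_3\to0,\\
\{\vr\vo\}\to-\vr\Div\vv,\qquad\{\chi\vo\}\to-\chi\Div\vv.
\end{gathered}
\end{equation}
\end{Lemma}

\begin{proof}
On $\mathcal U_r$, \eqref{k1} and the definition of $\cE_r$ give
\begin{equation}\label{k7}
\|h+\vr^\gamma+\vr|\vw|^2\|_{1,j}\lesssim e^j,\qquad |W|\lesssim r^{-4/3}.
\end{equation}
We also have $\|\cG\|_{1,j}\le e^{\ep j}\Gamma_r^2$.

\emph{Step 1: the size of $\vw$.} Let $\vR_j$ be the rigid field with the same means of $\vu$ and of the skew gradient as $\vu$ on $B_j$. The Korn and Sobolev--Poincar\'e inequalities give $\|\vu-\vR_j\|_{m,j}\lesssim jr\|\tD\vu\|_{q,j}$. Comparing $\vR_j$ with $\vR_1$ on $B_1$, and using \eqref{p3}, we obtain
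\begin{equation}\label{k8}
\|\vu-\vR_1\|_{m,j}\lesssim j^cr\|\tD\vu\|_{q,j}\lesssim re^{(b/2+\ep)j}\Gamma_r.
\end{equation}

For a rigid field $\vZ$ put $|\vZ|_r=|\vZ(x)|+r|\nabla\vZ|$. The $K_r$-measure of the set $\{|\vZ|<\lambda|\vZ|_r\}$ tends to zero with $\lambda$, uniformly in $\vZ$ and $r$. Since $[\vr^\gamma]\lesssim1$ and $[\vr]\ge1/M$, for small $\lambda$ this set carries at most half of the mass $[\vr]$. Therefore $[\vr|\vZ|^2]\gtrsim|\vZ|_r^2$.

Take $\vZ=\vR-\vR_1$. The Euler--Lagrange equation for $\vR$ reads
\[
[\vr|\vZ|^2]+r^{8/3}|\nabla\vZ|^2=[\vr(\vu-\vR_1)\cdot\vZ]-r^{8/3}W_1:\nabla\vZ.
\]
By \eqref{k1}, \eqref{k7} and \eqref{k8}, its right-hand side is $\lesssim|\vZ|_r\,r\Gamma_r$. Hence $|\vZ|_r\lesssim r\Gamma_r$. Treating $\vz$ by the Sobolev--Poincar\'e inequality, we conclude that
\begin{equation}\label{k9}
\begin{gathered}
\|\vw\|_{m,j}+\|\vz-[\vz]\|_{m,j}+\|\vo\|_{m,j}\lesssim re^{(b/2+\ep)j}\Gamma_r,\\
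|W|\lesssim|W_1|+\Gamma_r\lesssim r^{-2/3}\Gamma_r.
\end{gathered}
\end{equation}

\emph{Step 2: the bounds.} By \eqref{p3} and \eqref{k7},
\[
\|h\|_{\ell',j}+\|\tT\|_{\ell',j}\lesssim e^{(1+\ep)j/2}\Gamma_r.
\]
Since $\frac12+\frac1{2\gamma}+\frac2m<1$, we also have
\[
\big\|\vr|\vw|^2|\vo|\big\|_{1,j}\le\big\|\vr|\vw|^2\big\|_{1,j}^{1/2}\|\vr\|_{\gamma,j}^{1/2}\|\vw\|_{m,j}\|\vo\|_{m,j}
\lesssim r^2e^{(\frac12+\frac1{2\gamma}+b+2\ep)j}\Gamma_r^2.
\]
By the choice of $\ep$, all the series arising from \eqref{k1} converge. We obtain
\begin{gather*}
|I_1|\lesssim\Gamma_r^2,\qquad|I_2|\lesssim r\Gamma_r^2,\qquad|\{\vr\vo\}|+|\{\chi\vo\}|\lesssim\Gamma_r,\\
|I_3|\lesssim r^2|W|^2\Gamma_r+r^2|W|\Gamma_r^2.
\end{gather*}
The product of the bounds for $W$ in \eqref{k7} and \eqref{k9} is $r^2|W|^2\lesssim\Gamma_r$. This proves \eqref{k5}.

\emph{Step 3: the limits.} At almost every point, $\Gamma_r$ and $W$ stay bounded, so $I_2,I_3\to0$. Let $x$ be an $L^{\ell'}$-Lebesgue point of $\tT(t,\cdot)$. As $\tT$ is symmetric,
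\[
\{\tT\vw\}=-\tT(t,x):[\tD\vu]+\{(\tT-\tT(t,x))\vw\}.
\]
The last term is at most a constant times
\[
\Gamma_r\sum_jj^{d+1}e^{(-1+b/2+\ep)j}\|\tT-\tT(t,x)\|_{\ell',j}.
\]
The norms in this sum are bounded uniformly in $j$ and $r$, and each of them tends to zero with $r$. So $\{\tT\vw\}\to-\tT:\tD\vu$. Since $\Div\vo=\Div\vv$, the same argument gives $\{f\vo\}\to-f\Div\vv$ for $f=h,\vr,\chi$.
\end{proof}

We can now prove the renormalized form of \eqref{i4}.

\begin{Lemma}\label{L3}
Let $\Phi\in C^1([0,\infty)^2)$ be non-increasing in its second variable and vanish outside $[1/M,M]\times[0,M]$. Then, for a.a.\ $\tau$,
\begin{multline}\label{k10}
\int_\Omega\Phi(\vr,h)(\tau)-\int_\Omega\Phi(\vr_0,H(\vr_0))\ge\int_0^\tau\!\!\int_\Omega(\Phi-\vr\,\partial_1\Phi)\Div\vv\\
+\int_0^\tau\!\!\int_\Omega\partial_2\Phi\,\big(-(h+\Ov p)\Div\vv+\Ov\tS:\tD\vu-\cD\big),
\end{multline}
where $\Phi$ and its derivatives on the right are evaluated at $(\vr,h)$.
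\end{Lemma}

\begin{proof}
Let $L$ be large and put $X_r=([\vr],\,\cE_r+L[\chi])$. Extend $X_r$ to negative times by its initial value. We mollify \eqref{k3} and \eqref{k4} in time, apply the chain rule using $\partial_2\Phi\le0$, and remove the mollification.

The derivative $\partial_2\Phi$ vanishes if the second argument exceeds $M$, and $[\chi]$ is continuous. So only the part of $\zeta_r$ on the set where $[\chi]<(M+1)/L$ contributes. By Lemma \ref{L1},
\begin{multline*}
\int_\Omega\Phi(X_r)\Big|_0^\tau\ge\int_0^\tau\!\!\int_\Omega\Big(\Phi(X_r)[\Div\vv]+\partial_1\Phi(X_r)\{\vr\vo\}\Big)\\
+\int_0^\tau\!\!\int_\Omega\partial_2\Phi(X_r)\Big(I_1+I_2+I_3-[\cD+\Ov p\Div\vz]+L\Dr[\chi]\Big)-cL^{1/m-1/2},
\end{multline*}
with $c$ independent of $r$ and $L$.

Let $r\to0$. At a Lebesgue point where $\vr=0$, the function $\Phi$ and its derivatives vanish at $X_r$ for small $r$. At a Lebesgue point where $\vr>0$, we have $[\chi]\to0$ and
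\[
[h]\le\cE_r\le[h]+\tfrac12\big[\vr|\vu-\vu(t,x)|^2\big],
\]
so $X_r\to(\vr,h)$. In the same way $X_r(0)\to(\vr_0,H(\vr_0))$ almost everywhere on $\{\vr_0>0\}$.

The integrands vanish outside $\mathcal U_r$. By Lemma \ref{L2} they converge almost everywhere, with $\Dr[\chi]\to0$, and they are dominated by functions that converge in $L^1L^1$. We may therefore pass to the limit. Since $\tT:\tD\vu-\Ov p\Div\vz=\Ov\tS:\tD\vu-\Ov p\Div\vv$, letting $L\to\infty$ gives \eqref{k10}.
\end{proof}

\subsubsection{Strong convergence of the density}\label{s4}

On $\{\vr>0\}$ put $\cH=h-H(\vr)=\Ov{H(\sigma|\vr)}\ge0$. Let $0\le\beta\in C_c^1(0,\infty)$. Let $\xi\in C^1(\mathbb R)$ be non-increasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0<\lambda<1$ we use Lemma \ref{L3} with
\[
\Phi(\vr,h)=\beta(\vr)\,\xi\Big(\frac{h-H(\vr)}\lambda\Big).
\]
Since $\vr H'=H+p$, the integrand on the right of \eqref{k10} equals
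\[
(\beta-\vr\beta')\,\xi(\cH/\lambda)\Div\vv+\lambda^{-1}\beta\,\xi'(\cH/\lambda)\,Y,
\]
where
\[
Y=-\big(\cH+\Ov p-p(\vr)\big)\Div\vv+\Ov\tS:\tD\vu-\cD.
\]
Average \eqref{p4}, and \eqref{p5} with $D'=\tD\vu$, against the Young measure. As $\Ov\sigma=\vr$ and $\Ov D=\tD\vu$, we get
\[
Y\le c\big(|\Div\vv|+|\tD\vu|^2\big)\cH\quad\text{where }\beta(\vr)\ne0.
\]
On the set where $\beta(\vr)\neq0$ and $\cH\le1$, the function $h$ is bounded, so $|\tD\vu|^2\lesssim\cD$ is integrable there. Moreover $\xi'\le0$, and $(\cH/\lambda)\xi'(\cH/\lambda)\to0$ boundedly as $\lambda\to0$. Dominated convergence gives
\[
\int_\Omega\beta(\vr)1_{\{\cH=0\}}(\tau)\ge\int_\Omega\beta(\vr_0)+\int_0^\tau\!\!\int_\Omega\big(\beta(\vr)-\vr\beta'(\vr)\big)1_{\{\cH=0\}}\Div\vv.
\]
Now take a sequence of functions $\beta$ with $|\beta'|\le c$, such that $\beta(\vr)=\vr$ on intervals exhausting $(0,\infty)$. By \eqref{c7} the last integral tends to zero. Hence
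\[
\int_\Omega\vr\,1_{\{\cH=0\}}(\tau)\ge\int_\Omega\vr_0=\int_\Omega\vr(\tau).
\]

Thus $\cH=0$ almost everywhere on $\{\vr>0\}$. By strict convexity of $H$, the Young measure of $\vr_n$ is a Dirac mass there. It is also a Dirac mass on $\{\vr=0\}$, because $\vr_n\ge0$. Therefore $\vr_n\to\vr$ almost everywhere, and
\[
h=H(\vr),\quad\Ov p=p(\vr),\quad\Ov\tS=\tS(\vr,\tD\vu),\quad\cD\ge\tS(\vr,\tD\vu):\tD\vu.
\]
So \eqref{l1} is the desired system. If $\vz=0$, testing \eqref{l2} with functions of time gives \eqref{w5}. The regularity of $\vu$ for the original value of $b$ then follows from \eqref{p3} and Korn's inequality. Proposition \ref{P1} is proved.

\subsection{Proof of Theorem \ref{T1}}

Fix an admissible $\theta$. Put $g(\vr)=(1+\vr)^{\gamma\theta}$ in case (V), and $g(\vr)=(1+\vr)^{\gamma\theta}-\vr^{-k\theta}$ in case (C). Then
\begin{equation}\label{e1}
g'>0,\qquad|g|+\vr g'\lesssim H^\theta,\qquad pg\ge cH^s-C.
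\end{equation}
For $\ep,\delta\in(0,1]$ consider the system
\begin{gather}
\partial_t\vr+\Div(\vr\vv)=0,\qquad\vv=\vu+\delta\vp,\label{e2}\\
\vp=\nabla\Delta^{-1}(g(\vr)-g_0),\qquad g_0(t)=\int_\Omega g(\vr),\label{e3}\\
\vr(\partial_t\vu+\vv\cdot\nabla\vu)+\ep\Delta^4\vu=\Div\big(\tS(\vr,\tD\vu)-p(\vr)\tI\big).\label{e4}
\end{gather}
We use smooth data $\vr_{0,\delta}>0$ and $\vu_{0,\delta}$, obtained by truncation and mollification. They are chosen so that the initial density, momentum and energy converge in $L^1$ to $\vr_0,\vm_0,E_0$ as $\delta\to0$. The energy balance is
\begin{equation}\label{e5}
\frac d{dt}\int_\Omega\Big(\frac12\vr|\vu|^2+H(\vr)\Big)+\int_\Omega\Big(\tS:\tD\vu+\ep|\Delta^2\vu|^2+\delta\,p(\vr)(g(\vr)-g_0)\Big)=0.
\end{equation}
The last term has a non-negative integral, because $p$ and $g$ are both increasing.

\subsubsection{Solvability of the approximate problem}

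For given $\vu\in L^2W^{2,\infty}$, equations \eqref{e2}, \eqref{e3} read
\[
(\partial_t+\vv\cdot\nabla)\log\vr=-\Div\vu-\delta(g(\vr)-g_0).
\]
For a short time they have a unique positive solution in $L^\infty W^{1,\infty}$, depending continuously on $\vu$. It is obtained by iteration along characteristics. Differences are estimated in $L^2$, using that $g(\vr)\mapsto\vp$ is bounded from $L^2$ to $W^{1,2}$.

We have $g(\vr)\ge g_0$ at a maximum of $\vr$, and $g(\vr)\le g_0$ at a minimum. Hence $\|\log\vr\|_\infty$ grows by at most $\int\|\Div\vu\|_\infty\,dt$. Differentiating the equation gives
\[
\frac d{dt}\|\nabla\vr\|_\infty\le c(1+\|\nabla\vu\|_\infty+\|\nabla\vp\|_\infty)\|\nabla\vr\|_\infty+c\|\nabla^2\vu\|_\infty.
\]
The classical logarithmic estimate for singular integrals yields $\|\nabla\vp\|_\infty\le c\log(e+\|\nabla\vr\|_\infty)$. So $\nabla\vr$ stays bounded and the solution is global.

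We solve \eqref{e4} by the Galerkin method with trigonometric polynomials. The Galerkin solutions satisfy \eqref{e5}, which bounds $\nabla\vu$ in $L^2W^{1,\infty}$ for fixed $\ep$. Hence $\log\vr$ and $\nabla\vr$ are bounded, $\vu$ is bounded in $L^\infty L^2$, and the solutions exist on $[0,T]$. The terms $\vr\vv\cdot\nabla\vu$, $\Div\tS$ and $\nabla p$ are then bounded in $L^2L^2$. Testing with $\partial_t\vu$ bounds $\partial_t\vu$ in $L^2L^2$ and $\vu$ in $L^\infty H^4$. By compactness we obtain a strong solution $\vr_{\ep,\delta},\vu_{\ep,\delta}$, whose density is Lipschitz and bounded away from zero.

\subsubsection{Uniform bounds}

By \eqref{e5}, the energy and the dissipation are bounded uniformly in $\ep$ and $\delta$. Hence $\vu$ is bounded in $L^2W^{1,q}$, and $\vp$ is bounded in $L^\infty W^{1,1/\theta}$. Since $1/\theta>2$, the field $\vv$ is bounded in $L^2W^{1,q}$.

Next we use the identity
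\[
\partial_tg+\Div(g\vv)+(\vr g'-g)\Div\vv=0.
\]
As $\theta+1/q<1$, the Calder\'on--Zygmund and Sobolev inequalities give
\begin{equation}\label{e6}
\|\vp\|_{L^\infty W^{1,1/\theta}}+\|\partial_t\vp\|_{L^2L^{t_1}}+\|g_0\|_{W^{1,2}(0,T)}\lesssim1,\qquad\frac1{t_1}=\theta+\frac1m.
\end{equation}
In particular, $\vp$ is precompact in $C([0,T];L^m)$ and $g_0$ is precompact in $C[0,T]$.

The solutions satisfy \eqref{c1}--\eqref{c3} with $\vz=\delta\vp$, $\mathbf f=-\ep\Delta^4\vu$ and
\[
\langle k,\varphi\rangle=-\ep\iint\Delta^2\vu\cdot\big(\Delta^2(\varphi\vu)-\varphi\Delta^2\vu\big).
\]
Here $\sqrt\ep\,\Delta^2\vu$ is bounded in $L^2L^2$. By interpolation, $\sqrt\ep\,\vu\to0$ in $L^2H^3$. Thus $\mathbf f$ and $k$ tend to zero as $\ep\to0$ in the sense required by Proposition \ref{P1}, uniformly in $\delta$.

\subsubsection{The limit $\ep\to0$ and the pressure estimate}

Fix $\delta$. By \eqref{e1} and \eqref{e5}, $H(\vr_{\ep,\delta})$ is bounded in $L^sL^s$, with a bound depending on $\delta$. The product $pg$ is bounded below, and $\Ov{pg}\ge\Ov p\,\Ov g$ by monotonicity. Since $g_0$ converges uniformly, \eqref{c4} holds. The product $\Ov p\Div\vz$ is integrable because $\Ov g\in L^{s'}L^{s'}$.

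Proposition \ref{P1} gives a sequence $\ep\to0$ along which $\vr_{\ep,\delta}\to\vr_\delta$ almost everywhere. The limit solves \eqref{e2}--\eqref{e4} with $\ep=0$, in conservative form. It inherits the energy bounds and \eqref{e6}, and $H(\vr_\delta)\in L^sL^s$.

We claim that the norm $A=\|H(\vr_\delta)\|_{L^sL^s}$ is bounded uniformly in $\delta$. As in \cite{Li,FNP}, we test the momentum equation with $\vp$:
\[
\iint p(g-g_0)=\iint\big(\tS:\nabla\vp-\vr\vu\otimes\vv:\nabla\vp-\vr\vu\cdot\partial_t\vp\big)+\int_\Omega\vr\vu\cdot\vp\,\Big|_0^T.
\]
This is justified by mollifying $\vp$, in view of the following bounds. Since $1/\gamma+2/m+\theta<1$, the last three terms are controlled by the energy bounds and \eqref{e6}. So is $\iint pg_0$. Since $a+\theta<1$, we have $\|\tS\|_{L^sL^s}\lesssim A^{a/2}$. Also $\|\nabla\vp\|_{L^{s'}L^{s'}}\lesssim A^\theta$. Thus \eqref{e1} gives
\[
A^s\lesssim1+A^{a/2+\theta}.
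\]
As $a/2+\theta<s$, the claim follows.

\subsubsection{The limit $\delta\to0$}

Choose an admissible $\theta_1<\theta$. For fixed $\delta$, the sequence $H(\vr_{\ep,\delta})$ converges strongly to $H(\vr_\delta)$ in $L^{1+\theta_1}((0,T)\times\Omega)$. Hence for $\delta_n=1/n$ we can choose $\ep_n\le1/n$ such that $H(\vr_{\ep_n,\delta_n})$ is bounded in this space.

Along this diagonal sequence, $\vz_n=\delta_n\vp_n\to0$ in $L^\infty W^{1,2}$, and
\[
p(\vr_n)\Div\vz_n\ge-c\,\delta_nH(\vr_n).
\]
So \eqref{c4} holds with $\vz=0$. Proposition \ref{P1}, applied with $\theta_1$, yields a finite energy weak solution with data $\vr_0,\vm_0$. Theorem \ref{T1} is proved.

\begin{Remark}
In case (C) we have $\vJ=0$. By \eqref{l2}, the solution then satisfies the local energy inequality.
\end{Remark}

\section{Applications}\label{a}

\subsection{Examples}

All the coefficients below are arbitrary positive constants, and $\gamma\ge2$.

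\begin{enumerate}
\item \emph{Isentropic flow with unbounded viscosities.} Let $p=A\vr^\gamma$, $\mu=\mu_0+\mu_1\vr^\alpha$ and $\eta=\eta_0+\eta_1\vr^{\alpha'}$, with $0\le\alpha'\le\alpha$ or vice versa; let $\alpha$ denote the larger exponent. We are in case (V), with $a=\alpha/\gamma$. Theorem \ref{T1} applies if $\alpha<\gamma$ for $d=2$, and if $\gamma>3$ and $\alpha<2\gamma/3$ for $d=3$. The initial density may vanish.

\item \emph{Pure power laws.} Let $p=A\vr^\gamma-B\vr^{-k}$, $\mu=\mu_0\vr^\alpha$ and $\eta=\eta_0\vr^{\alpha'}$. With $\alpha$ again the larger exponent, take $a=\alpha/\gamma$ and $b=\alpha/k$. Theorem \ref{T1} applies if
\[
\frac\alpha\gamma+\frac\alpha k<\frac2d,\qquad\frac1\gamma+\frac{3\alpha}k<\frac4d-1.
\]
For any $\alpha>0$, this holds when $\gamma$ and $k$ are large enough.

\item \emph{Shallow water with a disjoining pressure.} Let $d=2$, and let $\tS=2\nu\vr(\tD\vu+\Div\vu\,\tI)$ be the stress derived in \cite{Ma}. Thus $\mu=\nu\vr$ and $\eta=3\nu\vr$, which violates \eqref{BD}. For $p=A\vr^2-B\vr^{-k}$ with $k>6$, global weak solutions exist without surface tension or friction.
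\end{enumerate}

\subsection{Weak-strong uniqueness}

The solutions of Theorem \ref{T1} agree with the strong solution as long as the latter exists. The proof follows \cite{FJN}, with \eqref{p5} taking care of the viscosities.

\begin{Theorem}\label{T2}
Under the hypotheses of Theorem \ref{T1}, let $\vr,\vu$ be a finite energy weak solution. Let $\tilde\vr>0$ and $\vU$ be of class $C^1([0,T]\times\Omega)$, with $\nabla^2\vU$ bounded, and suppose that they solve \eqref{i1}--\eqref{i3}. Then
\[
\cE(\tau)=\int_\Omega\Big(\frac12\vr|\vu-\vU|^2+H(\vr|\tilde\vr)\Big)(\tau)
\]
satisfies $\cE(\tau)\le c\,\cE(0)$ for a.a.\ $\tau\in(0,T)$. In particular, the two solutions coincide if they have the same initial data.
\end{Theorem}

\begin{proof}
Test \eqref{i2} with $\vU$, test \eqref{i1} with $\frac12|\vU|^2-H'(\tilde\vr)$, and combine the results with \eqref{w5}. Put $\vw=\vu-\vU$ and $\tilde\tS=\tS(\tilde\vr,\tD\vU)$. Using the equations for $\tilde\vr,\vU$, we obtain
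\begin{multline*}
\cE(\tau)+\int_0^\tau\!\!\int_\Omega\big(\tS(\vr,\tD\vu)-\tilde\tS\big):\tD\vw\le\cE(0)-\int_0^\tau\!\!\int_\Omega\vr\,\vw\otimes\vw:\nabla\vU\\
-\int_0^\tau\!\!\int_\Omega\Big(\big(p(\vr)-p(\tilde\vr)-p'(\tilde\vr)(\vr-\tilde\vr)\big)\Div\vU+\frac{\vr-\tilde\vr}{\tilde\vr}\,\Div\tilde\tS\cdot\vw\Big).
\end{multline*}
Let $Q=\int_\Omega\tS(\vr,\tD\vw):\tD\vw$. By \eqref{p5}, the spatial integral on the left is at least $Q/2-c\,\cE$. The convective term is bounded by $c\,\cE$, and so is the pressure term, by \eqref{p4}.

It remains to estimate $\int_\Omega|\vr-\tilde\vr||\vw|$. Where $\vr\ge\tilde\vr/2$, the integrand is $\lesssim\vr|\vw|^2+H(\vr|\tilde\vr)$. The set $\{\vr<\tilde\vr/2\}$ has measure $\lesssim\cE$. By \eqref{p3} and the Korn and Poincar\'e inequalities, $\|\vw\|_2^2\lesssim Q+\cE$. So this set contributes at most $\lambda Q+c(\lambda)\cE$, for any $\lambda>0$. We take $\lambda$ small and apply Gronwall's lemma.

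If the data agree, then $\cE=0$. Hence $\vr=\tilde\vr>0$ and $\vu=\vU$.
\end{proof}

\end{document}
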